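\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{S_{+}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}
\setlength\parskip{5pt}

\title[Differences of solutions to the thin obstacle problem]{Unique continuation for differences of solutions\\ to the thin obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 2008 Athanasopoulos, Caffarelli and Salsa brought Almgren's frequency function into the study of the thin obstacle problem. Its monotonicity shows that a non-zero solution vanishes to finite order at each free boundary point. The frequency of the difference of two solutions is not monotone, and it has been controlled only at special points and for special comparison solutions. We prove that, in every dimension and for every obstacle, the difference of any two solutions satisfies a doubling inequality at every point of the thin space. The doubling exponent is bounded by a constant multiple of its value at unit scale. Consequently, two solutions which have contact of infinite order at a single point coincide. We also show that for an integer $k\geq1$, a non-zero difference of entire solutions cannot be $o(|x|^{k})$ both at the origin and at infinity. The results hold as well for the obstacle problem for $(-\Delta)^{s}$ with $0<s\leq1/2$, and for general convex boundary energies, scalar or vectorial.
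\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the order of contact between two solutions of the thin obstacle (or Signorini) problem. Such a solution is a harmonic function in a half-ball which, on the flat part of the boundary, lies above an obstacle and has non-negative outward normal derivative, vanishing wherever the obstacle is not touched. The basic question is whether two distinct solutions can agree to infinite order at a free boundary point. For a single solution with zero obstacle, finiteness of the vanishing order is the starting point of the regularity theory. The finer parts of that theory study the difference between a solution and a comparison solution, such as a blow-up, and for differences the question has, to our knowledge, remained open. We answer it here at every point, in every dimension and in quantitative form.

The argument uses only convexity of the boundary condition, so we work in the following setting. Let $n\geq2$ and write $x=(x',y)\in\R^{n-1}\times\R$. For $x_{0}\in\{y=0\}$ put $B_{r}^{+}(x_{0})=B_{r}(x_{0})\cap\{y>0\}$ and $B_{r}'(x_{0})=B_{r}(x_{0})\cap\{y=0\}$, omitting $x_0$ when it is the origin. Fix
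\[
a\in[0,1),\qquad s=\frac{1-a}{2}\in\Big(0,\frac12\Big].
\]
The spaces $L^{2}$ and $H^{1}$ are always taken with the weight $y^{a}$. Let $j:\R^{n-1}\times\R^{m}\to[0,\infty]$ be a Borel function which is convex in its second variable, and let
\[
\cE(u)=\frac12\int_{B_{1}^{+}}|Du|^{2}y^{a}\,dx+\int_{B_{1}'}j(x',u)\,dx'.
\]
We call $u\in H^{1}(B_{1}^{+};\R^{m})$ a \emph{solution} if $\cE(u)<\infty$ and $\cE(u)\leq\cE(\widetilde u)$ whenever $\widetilde u=u$ outside a compact subset of $B_{1}$. Solutions in other balls are defined in the same way, and an \emph{entire} solution is a solution in every ball.

The thin obstacle problem with obstacle $\psi$ is the case $a=0$, $m=1$, with $j(x',\xi)=0$ for $\xi\geq\psi(x')$ and $j(x',\xi)=\infty$ otherwise. The same $j$ with $a>0$ gives the extension formulation of the obstacle problem for $(-\Delta)^{s}$ (\cite{CS}, \cite{CSS}). Other choices of $j$ give friction laws and systems of membranes ordered along the thin space. No regularity of $\psi$ or of $j$ is assumed.

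\subsection{The work of Athanasopoulos, Caffarelli and Salsa}
Let $u$ be a non-zero solution of the thin obstacle problem with $\psi=0$. It was shown in \cite{ACS} that Almgren's frequency function
\[
r\mapsto\frac{r\int_{B_{r}^{+}(x_{0})}|Du|^{2}}{\int_{\partial B_{r}(x_{0})\cap\{y>0\}}u^{2}}
\]
is non-decreasing; the case $a\neq0$ is in \cite{CSS}. This gives a doubling inequality, finite vanishing order and the existence of non-zero blow-ups.

The proof of monotonicity has two ingredients, which come from variations of the values of $u$ and from variations of the domain. A difference $w=u_{1}-u_{2}$ of solutions retains the first as an inequality, $w\,\partial_{\nu}w\leq0$ on the thin space, where $\nu$ is the outward normal. It does not retain the second, and its frequency can decrease. For instance, with $n=2$ and $z=x_{1}+iy$, the function
\begin{equation}\label{example}
w=\operatorname{Re}z^{3/2}-\operatorname{Re}(z-1)^{3/2}
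\end{equation}
is a difference of two solutions. It vanishes to order exactly $1$ at $z=-1$ and grows like $|z|^{1/2}$ at infinity.

\subsection{The present work}
Let $u_{1},u_{2}$ be solutions for the same $j$, and write
\[
w=u_{1}-u_{2},\qquad M(x_{0},r)=\int_{B_{r}^{+}(x_{0})}|w|^{2}y^{a}\,dx.
\]
Throughout, $c$ and $C$ denote positive constants which depend only on $n$ and $a$. Our main result is the following.

\noindent\textbf{Theorem A.} \emph{Let $u_{1},u_{2}$ be distinct solutions in $B_{1}^{+}$, and let $N=\log\big(M(0,1)/M(0,1/4)\big)$. Then for every $x_{0}\in B_{1/2}'$ and every $r\in(0,1/8]$,
\begin{equation}\label{doubling}
M(x_{0},2r)\leq e^{CN}M(x_{0},r)\qquad\text{and}\qquad M(x_{0},r)\geq r^{CN}M(0,1).
\end{equation}
In particular, if two solutions satisfy $M(x_{0},r)=O(r^{k})$ as $r\to0$ for every $k$ at one point $x_{0}\in B_{1}'$, then they coincide.}

Linear dependence on $N$ is optimal, as one sees from $u_{1}=\operatorname{Re}(x_{1}+iy)^{2k}$ and $u_{2}=0$. Theorem~A makes it possible to blow up a difference at any point, with no information on the blow-ups of $u_{1}$ and $u_{2}$ themselves. It also has an infinitesimal form.

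\noindent\textbf{Corollary.} \emph{{\rm(i)} In the setting of Theorem~A, every sequence $r_{i}\downarrow0$ has a subsequence along which the functions
\[
w(x_{0}+r_{i}\,\cdot\,)\big/\big(r_{i}^{-n-a}M(x_{0},r_{i})\big)^{1/2}
\]
converge in $L^{2}(B_{R}^{+})$, for every $R$, to a non-zero limit.}

\noindent\emph{{\rm(ii)} Let $u$ solve the obstacle problem in $B_{1}^{+}$ with $\psi=0$. Let $Xu$ be one of $D_{i}u$, $x_{i}D_{l}u-x_{l}D_{i}u$ $(i,l<n)$ or $x\cdot Du-\lambda u$ $(\lambda\in\R)$. If $Xu$ vanishes to infinite order in $L^{2}$ at one point of $B_{1}'$, then $Xu\equiv0$.}

Although the frequency of $w$ is not monotone, there is a substitute for monotonicity which holds at the integers. Define the lower and upper vanishing orders of $w$ at $x_{0}$ to be the lower and upper limits, as $r\to0$, of $\log\big(r^{-n-a}M(x_{0},r)\big)/(2\log r)$.

\noindent\textbf{Theorem B.} \emph{{\rm(i)} If $u_{1},u_{2}$ are distinct solutions in $B_{1}^{+}$ and $x_{0}\in B_{1}'$, then there is an integer $k\geq0$ such that the lower and upper vanishing orders of $w$ at $x_{0}$ both lie in $[k,k+1]$.}

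\noindent\emph{{\rm(ii)} Let $u_{1},u_{2}$ be entire solutions, let $x_{0}\in\{y=0\}$ and let $k\geq1$ be an integer. If
\[
\liminf_{r\to0}\frac{M(x_{0},r)}{r^{n+a+2k}}=0=\liminf_{r\to\infty}\frac{M(x_{0},r)}{r^{n+a+2k}},
\]
then $u_{1}=u_{2}$.}

Thus an entire solution of growth $o(|x|^{k})$ is determined among such solutions by its behaviour to order $k$ at any one point of the thin space, just as a polynomial is. Example \eqref{example} shows that (ii) is false for $k=3/4$, so the restriction to integers cannot be dropped.

Both theorems come from the following estimate, in which $r=|x|$.

\noindent\textbf{Theorem C.} \emph{Let $u_{1},u_{2}$ be solutions in $B_{R}^{+}$, let $0<\rho\leq4R/9$ and let $k\geq1$ be an integer. Then
\[
\int_{B^{+}_{2R/3}\setminus B_{3\rho/2}}r^{2-n-a}\left|\frac{\partial(w/r^{k})}{\partial r}\right|^{2}y^{a}\,dx\leq Ck^{4}\int_{A}\frac{|w|^{2}}{r^{n+a+2k}}\,y^{a}\,dx,
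\]
where $A=(B^{+}_{3\rho/2}\setminus B_{\rho})\cup(B^{+}_{R}\setminus B_{2R/3})$.}

The left hand side has the form familiar from the Hardt--Simon inequality \cite{HS} and from Weiss's monotonicity formula \cite{Wei}. Those results are obtained by domain variations, which play no role here. Our proof needs $s\leq1/2$ and a flat thin space, and we make no claim in other cases.

\subsection{Other related work}
For the zero obstacle, the frequency of $u-q$ has been controlled for certain homogeneous solutions $q$. When $q$ is a polynomial blow-up at a point of even frequency, Fern\'andez-Real and Jhaveri \cite{FJ} showed that this frequency is monotone, extending the analysis of Garofalo and Petrosyan \cite{GP}. Their argument uses the harmonicity of $q$ across the thin space.

The closest earlier work is that of Franceschini and Serra \cite{FS}. They take for $q$ a two-dimensional solution of degree $\lambda\in\frac32+2\mathbb{N}$ and assume that $u-q=O(|x|^{\lambda+\beta})$ for some $\beta>0$. They then prove that a truncated frequency of $u-q$ is almost monotone. Because of the truncation, this does not exclude contact of infinite order. Entire solutions have been classified under compactness assumptions on the contact set or on its complement in \cite{ERW} and \cite{FY}.

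Formally, $w$ satisfies a Robin condition $\partial_{\nu}w+Vw=0$, where $V$ takes values in $[0,\infty]$ and is otherwise unknown. Existing results on strong unique continuation for Robin and fractional problems assume integrability or regularity of $V$ (see \cite{Rul}, \cite{Li}, \cite{Pra}). Those for Dirichlet--Neumann junctions and cracks assume a regular interface (\cite{DF}, \cite{DFV}). Neither kind of hypothesis is available for $w$.

Several of our techniques are borrowed. Separation of variables on a cylinder is standard for Carleman estimates, and is used for the weighted equation by R\"uland \cite{Rul}. Positivity of an operator against a power weight is Maz'ya's method of weighted positivity, which Eilertsen \cite{Eil} developed for the fractional Laplacian with the fundamental solution as weight. Franceschini and Savin \cite{FSa} used the signs of the boundary data of separated harmonic functions to exclude frequencies in the intervals $(2k,2k+1)$. Choosing the exponent of the weight proportional to $N$ goes back to Donnelly and Fefferman \cite{DoF}.

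\section{Outline of the method and plan of the article}

Put $\tau=\log r$ and regard $v=w/r^{k}$ as a function on the cylinder $\R\times\Sp$, where $\Sp$ is the upper unit hemisphere. Let $f$ be $v$ multiplied by a cut-off function of $\tau$. The proof has four steps.

\noindent\textbf{Step 1} (Section~\ref{sec:prelim}). The inequality $w\,\partial_{\nu}w\leq0$ bounds
\[
\int\big(\|f'\|^{2}+q(f)\big)\,d\tau,\qquad q(f)=\|\nabla f\|^{2}-k(k+n-2+a)\|f\|^{2},
\]
by the size of $v$ in the cut-off region. This is the only use made of the boundary condition. The form $q$ has many negative directions, so the bound gives nothing by itself.

\noindent\textbf{Step 2} (Section~\ref{sec:hemisphere}). We prove that $q$ is non-negative on the angular part of every solution of the interior equation which is homogeneous of complex degree $k+it$, where $t\neq0$ (Lemma~\ref{positivity}). No boundary condition is imposed here. This is the central point of the article, and the place where $k$ must be an integer. By Plancherel's theorem, $\int q\,d\tau\geq0$ for every finite energy solution on the whole cylinder.

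\noindent\textbf{Step 3} (Section~\ref{sec:estimates}). The function $f$ solves the equation only up to an error supported near the two ends, and we remove this error by subtracting a particular solution. The degree $k$ is resonant for the Neumann problem. We therefore impose the Dirichlet condition on the modes having the parity of $k$, and the Neumann condition on the others (Lemma~\ref{corrector}). The resulting particular solution decays exponentially away from the ends, and Theorem~C follows.

\noindent\textbf{Step 4} (Sections~\ref{sec:estimates} and \ref{sec:proofs}). Theorem~C gives a three sphere inequality. Its logarithmic loss depends only on the distance to the nearer end. With $k$ comparable to $N$, this is enough for doubling at all smaller scales.

Two elementary facts about the Gamma function are proved in the appendix.

\section{Preliminaries}\label{sec:prelim}

We use without comment the trace and compact embedding theorems for the Sobolev spaces with weight $y^{a}$.

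\subsection{Dissipative functions}
\begin{definition}
Let $B$ be a ball centred on $\{y=0\}$. A function $w\in H^{1}(B^{+};\R^{m})$ is \emph{dissipative} in $B^{+}$ if $\operatorname{div}(y^{a}Dw)=0$ in $B^{+}$ and
\begin{equation}\label{dissipative}
\int_{B^{+}}Dw\cdot D(\zeta w)\,y^{a}\,dx\leq0
\end{equation}
for every Lipschitz function $\zeta\geq0$ with compact support in $B$.
\end{definition}

The function $\zeta$ need not vanish on the thin space. The property is preserved by restriction to smaller balls, by dilations and by translations along the thin space. The next lemma is well known for the thin obstacle problem (see \cite{FS}).

\begin{lemma}\label{difference}
The difference of two solutions is dissipative.
\end{lemma}

\begin{proof}
Variations supported in $\{y>0\}$ give the equation. Let $0<\varepsilon\sup\zeta\leq1$, and put $\widetilde u_{1}=u_{1}-\varepsilon\zeta w$ and $\widetilde u_{2}=u_{2}+\varepsilon\zeta w$. Convexity gives $j(x',\widetilde u_{1})+j(x',\widetilde u_{2})\leq j(x',u_{1})+j(x',u_{2})$. Hence
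\begin{align*}
0&\leq\cE(\widetilde u_{1})+\cE(\widetilde u_{2})-\cE(u_{1})-\cE(u_{2})\\
&\leq-\varepsilon\int Dw\cdot D(\zeta w)\,y^{a}+\varepsilon^{2}\int|D(\zeta w)|^{2}y^{a}.
\end{align*}
Divide by $\varepsilon$ and let $\varepsilon\to0$.
\end{proof}

We shall prove Theorems A, B and C for arbitrary dissipative functions. On $\Sp=\{\omega\in S^{n-1}:\omega_{n}>0\}$ we use the measure $\omega_{n}^{a}\,d\omega$. We write $\|\cdot\|$ for the corresponding $L^{2}$ norm and $\nabla$ for the spherical gradient, and set
\[
H(x_{0},r)=\|w(x_{0}+r\,\cdot\,)\|^{2}.
\]

\begin{lemma}\label{elementary}
Let $w$ be dissipative in $B_{R}^{+}(x_{0})$.
\begin{itemize}
\item[(a)] $H(x_{0},\cdot)$ is non-decreasing on $(0,R)$. Consequently
\begin{equation}\label{HM}
c\,H(x_{0},r/2)\leq r^{-n-a}M(x_{0},r)\leq H(x_{0},r),
\end{equation}
and $r^{-n-a}M(x_{0},r)$ is non-decreasing.
\item[(b)] If $w$ vanishes on a non-empty open set, then $w\equiv0$.
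\item[(c)] A sequence of dissipative functions which is bounded in $L^{2}(B_{R}^{+}(x_{0}))$ has a subsequence converging in $L^{2}$ on each smaller concentric half-ball. The limit is dissipative there.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), take $\zeta=\zeta(|x-x_{0}|)$ non-increasing in \eqref{dissipative}. This gives
\[
0\leq\int\zeta|Dw|^{2}y^{a}\leq-\frac12\int_{0}^{R}\zeta'(r)\,r^{n-1+a}\,\partial_{r}H(x_{0},r)\,dr.
\]
Since $-\zeta'$ can be any bounded non-negative function with compact support in $(0,R)$, we have $\partial_{r}H\geq0$. The other assertions in (a) follow from $M(x_{0},r)=\int_{0}^{r}t^{n-1+a}H(x_{0},t)\,dt$.

Part (b) holds because $w$ is real analytic in $\{y>0\}$.

For (c), the choice $\zeta=\eta^{2}$ gives $\int\eta^{2}|Dw|^{2}y^{a}\leq4\int|D\eta|^{2}|w|^{2}y^{a}$. So a subsequence converges strongly in $L^{2}$ and weakly in $H^{1}$ on smaller half-balls. The left side of \eqref{dissipative} is lower semicontinuous under this convergence.
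\end{proof}

\subsection{The energy inequality on the cylinder}
Let $\Delta_{a}=\omega_{n}^{-a}\operatorname{div}(\omega_{n}^{a}\nabla\,\cdot\,)$ on $\Sp$, and put
\[
\mu(z)=z(z+n-2+a),\qquad z\in\mathbb{C}.
\]
The function $r^{z}P(\omega)$ solves $\operatorname{div}(y^{a}D\,\cdot\,)=0$ if and only if $\Delta_{a}P+\mu(z)P=0$. Fix an integer $k\geq1$ and define
\[
\kappa=2k+n-2+a,\qquad q(\varphi)=\|\nabla\varphi\|^{2}-\mu(k)\|\varphi\|^{2}.
\]
Then $2\leq\kappa\leq Ck$ and $\mu(k)=k(\kappa-k)\leq\kappa^{2}$. For real $t$,
\begin{equation}\label{mu}
\mu(k+it)=\mu(k)-t^{2}+i\kappa t.
\end{equation}
If $w$ is dissipative in $B_{R}^{+}$, put $v(\tau,\omega)=e^{-k\tau}w(e^{\tau}\omega)$ for $\tau<\log R$. Denoting derivatives in $\tau$ by primes, we have
\[
\cL v:=v''+\kappa v'+\Delta_{a}v+\mu(k)v=0.
\]

\begin{lemma}\label{energy}
For every Lipschitz function $\chi(\tau)$ with compact support in $(-\infty,\log R)$,
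\begin{gather}
\int\big(\|(\chi v)'\|^{2}+q(\chi v)\big)\,d\tau\leq\int\big((\chi')^{2}-\kappa\chi\chi'\big)\|v\|^{2}\,d\tau,\label{energy1}\\
\int\chi^{2}\big(\|v'\|^{2}+\|\nabla v\|^{2}\big)\,d\tau\leq C\kappa^{2}\int\big(\chi^{2}+(\chi')^{2}\big)\|v\|^{2}\,d\tau.\label{energy2}
\end{gather}
\end{lemma}

\begin{proof}
Take $\zeta=r^{-\kappa}\chi(\log r)^{2}$ in \eqref{dissipative}. The powers of $r$ cancel, and we obtain
\[
\iint(v'+kv)\cdot\big((\chi^{2}v)'-(\kappa-k)\chi^{2}v\big)+\chi^{2}|\nabla v|^{2}\leq0,
\]
where the integral is over the cylinder. Now use the identities
\begin{gather*}
v'\cdot(\chi^{2}v)'=|(\chi v)'|^{2}-(\chi')^{2}|v|^{2},\\
\iint v\cdot(\chi^{2}v)'=-\iint\chi^{2}v\cdot v'=\iint\chi\chi'|v|^{2}.
\end{gather*}
This gives \eqref{energy1}. Inequality \eqref{energy2} follows from it, since $\mu(k)\leq\kappa^{2}$ and $\chi v'=(\chi v)'-\chi'v$.
\end{proof}

\section{Solutions of complex degree on the hemisphere}\label{sec:hemisphere}

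Functions in this section are scalar. The results apply componentwise to vector valued functions.

\subsection{Separation of variables}
Write $\omega=(\xi\cos\theta,\sin\theta)$ with $\xi\in S^{n-2}$ and $0<\theta\leq\pi/2$. Let $Y$ run through an orthonormal basis of spherical harmonics on $S^{n-2}$, and let $l$ denote the degree of $Y$. When $n=2$ there are two such functions, with $l=0$ and $l=1$. The subspaces of functions $p(\theta)Y(\xi)$ decompose $L^{2}(\Sp)$ and $H^{1}(\Sp)$ orthogonally, and the decomposition commutes with $\Delta_{a}$.

Suppose that $P=p(\theta)Y(\xi)$ is a smooth solution of $\Delta_{a}P+\mu(z)P=0$ in $\Sp$. Writing $p=\cos^{l}\theta\;g(\cos^{2}\theta)$, one finds that $g$ solves the hypergeometric equation with parameters
\[
\alpha=\frac{l-z}{2},\qquad\beta=\frac{l+z+n-2+a}{2},\qquad c_{l}=l+\frac{n-1}{2}.
\]
These satisfy $c_{l}-\alpha-\beta=s$. Smoothness at $\theta=\pi/2$ forces $g$ to be a multiple of ${}_{2}F_{1}(\alpha,\beta;c_{l};\cdot)$, and we normalize the multiple to be $1$. The connection formula between the points $0$ and $1$ (\cite[\S15.8]{DLMF}) gives
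\[
p(\theta)=p_{0}\,h_{0}(\theta^{2})+p_{1}\,\theta^{2s}h_{1}(\theta^{2})
\]
near $\theta=0$, where $h_{0},h_{1}$ are analytic, $h_{0}(0)=h_{1}(0)=1$, and
\begin{equation}\label{p0p1}
p_{0}=\frac{\Gamma(c_{l})\Gamma(s)}{\Gamma(\alpha+s)\Gamma(\beta+s)},\qquad p_{1}=\frac{\Gamma(c_{l})\Gamma(-s)}{\Gamma(\alpha)\Gamma(\beta)}.
\end{equation}
In particular $p(0)=p_{0}$ and $\theta^{a}p'(\theta)\to2sp_{1}$ as $\theta\to0$. Integration by parts therefore yields
\begin{equation}\label{green}
\|\nabla P\|^{2}-\mu(z)\|P\|^{2}=-2s\,p_{1}\overline{p_{0}}.
\end{equation}

Each Neumann or Dirichlet eigenvalue of $-\Delta_{a}$ equals $\mu(\sigma)$ for a unique $\sigma\geq0$. The Neumann condition is $p_{1}=0$ and the Dirichlet condition is $p_{0}=0$. So by \eqref{p0p1}, the eigenvalues on the subspace belonging to $Y$ are given by
\begin{equation}\label{spectrum}
\begin{aligned}
\sigma&\in l+\{0,2,4,\dots\}&&\text{(Neumann)},\\
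\sigma&\in l+2s+\{0,2,4,\dots\}&&\text{(Dirichlet)}.
\end{aligned}
\end{equation}

\subsection{Positivity at integer degrees}
\begin{lemma}\label{positivity}
Let $k\geq1$ be an integer and let $t\in\R\setminus\{0\}$. If $P\in H^{1}(\Sp;\mathbb{C})$ satisfies $\Delta_{a}P+\mu(k+it)P=0$ in the open hemisphere, then $q(P)\geq0$.
\end{lemma}

\begin{proof}
After conjugating we may assume that $t>0$. By orthogonality we may assume that $P=p(\theta)Y(\xi)$, normalized as above, with $z=k+it$. If $l\geq k$, then \eqref{spectrum} gives $\|\nabla P\|^{2}\geq\mu(l)\|P\|^{2}\geq\mu(k)\|P\|^{2}$. So let $l<k$.

Put $\gamma(\zeta)=\Gamma(\zeta+s)/\Gamma(\zeta)$. The numbers $\alpha$ and $\beta$ are not real, so $p_{0}$ and $p_{1}$ are non-zero. Since $\Gamma(-s)<0$, it follows from \eqref{mu}, \eqref{p0p1} and \eqref{green} that
\begin{equation}\label{green2}
q(P)+(t^{2}-i\kappa t)\|P\|^{2}=b\,\gamma(\alpha)\gamma(\beta)
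\end{equation}
for some $b>0$. We estimate the argument of the right hand side.

By Euler's reflection formula,
\[
\gamma(\alpha)=\frac{\sin\pi\alpha}{\sin\pi(\alpha+s)}\,\gamma(\alpha^{*}),\qquad\alpha^{*}=1-s-\alpha=\frac{k-l+1+a+it}{2}.
\]
Both $2\alpha^{*}$ and $2\beta=k+l+n-2+a+it$ have imaginary part $t$ and real part in $(0,\kappa]$. Their arguments are therefore at least
\[
\vartheta:=\arctan(t/\kappa).
\]
By Lemma~\ref{gamma1}, $\gamma(\alpha^{*})\gamma(\beta)$ has an argument $\delta$ with $2s\vartheta\leq\delta<\pi$.

Since $l-k$ is an integer, Lemma~\ref{gamma2} applies to $\alpha=(l-k-it)/2$. It shows that $\sin\pi\alpha/\sin\pi(\alpha+s)$ has argument $\varepsilon-\pi/2$, where
\[
(1-2s)\vartheta\leq(1-2s)\arctan(\pi t/2)\leq\varepsilon<\pi/2.
\]
Let $\eta=\delta+\varepsilon$, so that $\vartheta\leq\eta<3\pi/2$. Then \eqref{green2} becomes
\[
q(P)+(t^{2}-i\kappa t)\|P\|^{2}=b'(\sin\eta-i\cos\eta)
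\]
with $b'>0$. The imaginary parts give $b'\cos\eta=\kappa t\|P\|^{2}>0$, and hence $\eta\in[\vartheta,\pi/2)$. The real parts now give
\[
q(P)+t^{2}\|P\|^{2}=\kappa t\tan\eta\;\|P\|^{2}\geq\kappa t\tan\vartheta\;\|P\|^{2}=t^{2}\|P\|^{2}.\qedhere
\]
\end{proof}

\begin{corollary}\label{positivity2}
If $P\in H^{1}(\R\times\Sp)$ satisfies $\cL P=0$ in the open cylinder, then $\int_{\R}q(P)\,d\tau\geq0$.
\end{corollary}

\begin{proof}
Let $\widehat P(t)=\int e^{-it\tau}P(\tau)\,d\tau$, which belongs to $H^{1}(\Sp)$ for a.e.\ $t$. Test the equation against a countable dense family in $C^{1}_{c}(\Sp)$. By \eqref{mu}, we find that $\Delta_{a}\widehat P(t)+\mu(k+it)\widehat P(t)=0$ for a.e.\ $t$. Now apply Lemma~\ref{positivity} and Plancherel's theorem.
\end{proof}

\subsection{A particular solution with exponential decay}
\begin{lemma}\label{corrector}
Let $F\in L^{2}(\R\times\Sp)$ be supported in $\{|\tau-\tau_{0}|\leq1\}$. There is $Z\in H^{1}(\R\times\Sp)$ with $\cL Z=F$ in the open cylinder and
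\[
\int_{\R}e^{2s|\tau-\tau_{0}|}\big(\|\nabla Z\|^{2}+\kappa^{2}\|Z\|^{2}\big)\,d\tau\leq C\int_{\R}\|F\|^{2}\,d\tau.
\]
The constant $C$ does not depend on $k$.
\end{lemma}

\begin{proof}
We may take $\tau_{0}=0$. In the subspace belonging to $Y$, choose an orthonormal basis of Dirichlet eigenfunctions if $l-k$ is even, and of Neumann eigenfunctions if $l-k$ is odd. Together these form an orthonormal basis $\{\varphi_{i}\}$ of $L^{2}(\Sp)$. Its elements are also orthogonal in $H^{1}$, and $\|\nabla\varphi_{i}\|^{2}=\mu(\sigma_{i})$. By \eqref{spectrum}, each $\sigma_{i}-k$ is either an odd integer or an element of $2s+2\mathbb{Z}$. Hence $|\sigma_{i}-k|\geq2s$.

Write $F=\sum F_{i}(\tau)\varphi_{i}$ and consider the equations
\[
Z_{i}''+\kappa Z_{i}'+\big(\mu(k)-\mu(\sigma_{i})\big)Z_{i}=F_{i}.
\]
The characteristic roots are $\sigma_{i}-k$ and $-(\sigma_{i}+k+n-2+a)$, both of modulus at least $2s$. So there is a unique bounded solution $Z_{i}$, and it is $O(e^{-2s|\tau|})$.

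For $b\in\{-s,0,s\}$ and $z=k+b+it$, the Fourier transform of $e^{-b\tau}Z_{i}$ is that of $e^{-b\tau}F_{i}$ divided by $\mu(z)-\mu(\sigma_{i})$. Moreover
\[
|\mu(z)-\mu(\sigma_{i})|=|z-\sigma_{i}|\,|z+\sigma_{i}+n-2+a|\geq c\,(\kappa+\sigma_{i}+|t|).
\]
Since $\mu(\sigma_{i})\leq(\sigma_{i}+\kappa)^{2}$, Plancherel's theorem gives
\[
\int e^{-2b\tau}\big(|Z_{i}'|^{2}+(\mu(\sigma_{i})+\kappa^{2})|Z_{i}|^{2}\big)\,d\tau\leq C\int|F_{i}|^{2}\,d\tau.
\]
Summing over $i$ and over $b=\pm s$, we see that $Z=\sum Z_{i}\varphi_{i}$ has the required properties.
\end{proof}

\section{A priori estimates}\label{sec:estimates}

\subsection{The radial derivative}
Let $\ell=\log(3/2)$.

\begin{theorem}\label{key}
Let $w$ be dissipative in $B_{R}^{+}$, let $k\geq1$ be an integer and let $v=e^{-k\tau}w(e^{\tau}\omega)$. Let $\tau_{-}+2\ell\leq\tau_{+}\leq\log R$, and put
\[
E=\int_{\tau_{-}}^{\tau_{-}+\ell}\|v\|^{2}\,d\tau+\int_{\tau_{+}-\ell}^{\tau_{+}}\|v\|^{2}\,d\tau,\qquad d(\tau)=\min\{|\tau-\tau_{-}|,|\tau-\tau_{+}|\}.
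\]
Then, with $I=[\tau_{-}+\ell,\tau_{+}-\ell]$,
\[
\int_{I}\|v'\|^{2}\,d\tau\leq Ck^{4}E,\qquad\text{and}\qquad\|v(\tau)\|^{2}\leq Ck^{4}d(\tau)E\quad\text{for }\tau\in I.
\]
\end{theorem}

\begin{proof}
Choose a smooth function $0\leq\chi\leq1$ with $|\chi'|+|\chi''|\leq C$, which is supported in $[\tau_{-}+\ell/3,\tau_{+}-\ell/3]$ and equals $1$ on $[\tau_{-}+2\ell/3,\tau_{+}-2\ell/3]$. Put
\[
f=\chi v,\qquad J=\int_{\R}\|f'\|^{2}\,d\tau.
\]
Since $f$ vanishes at $\tau_{-}$ and at $\tau_{+}$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{pointwise}
\|f(\tau)\|^{2}\leq d(\tau)J.
\end{equation}
It is therefore enough to prove that $J\leq C\kappa^{4}E$. By \eqref{energy1},
\begin{equation}\label{J1}
J\leq C\kappa E-\int q(f)\,d\tau.
\end{equation}

The function $F=\cL f=\chi''v+2\chi'v'+\kappa\chi'v$ is supported in the middle thirds of the two intervals which define $E$. Applying \eqref{energy2} with cut-off functions supported in those intervals, we get $\int\|F\|^{2}\,d\tau\leq C\kappa^{2}E$. Apply Lemma~\ref{corrector} to each of the two pieces of $F$, with $\tau_{0}=\tau_{\pm}$, and add the results. This produces $Z\in H^{1}(\R\times\Sp)$ with $\cL Z=F$ and
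\begin{equation}\label{Z}
\int e^{2sd}\big(\|\nabla Z\|^{2}+\kappa^{2}\|Z\|^{2}\big)\,d\tau\leq C\kappa^{2}E.
\end{equation}
Corollary~\ref{positivity2} applies to $P=f-Z$. Let $q(\cdot,\cdot)$ denote the bilinear form associated with $q$. Then $q(f)=q(P)+2q(f,Z)-q(Z)$, and so by \eqref{Z},
\begin{equation}\label{J2}
-\int q(f)\,d\tau\leq C\kappa^{2}E+2\int|q(f,Z)|\,d\tau.
\end{equation}

It remains to bound the last term. By \eqref{pointwise} we have $\int e^{-2sd}\|f\|^{2}\,d\tau\leq CJ$. Using \eqref{energy2} with $\chi e^{-sd}$ in place of $\chi$, we deduce that
\begin{align*}
\int e^{-2sd}\big(\|\nabla f\|^{2}+\kappa^{2}\|f\|^{2}\big)\,d\tau&\leq C\kappa^{2}\int e^{-2sd}\big(\chi^{2}+(\chi')^{2}\big)\|v\|^{2}\,d\tau\\
&\leq C\kappa^{2}(J+E).
\end{align*}
Combining this with \eqref{Z} and the bound $\mu(k)\leq\kappa^{2}$ gives
\[
\int|q(f,Z)|\,d\tau\leq C\kappa^{2}\sqrt{E(J+E)}.
\]
By \eqref{J1} and \eqref{J2}, we conclude that $J\leq C\kappa^{2}E+C\kappa^{2}\sqrt{EJ}$. Hence $J\leq C\kappa^{4}E$.
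\end{proof}

\subsection{Three spheres and doubling}
In this subsection we write $H(r)=H(0,r)$ and $G_{k}(r)=r^{-2k}H(r)$. Thus $G_{k}(r)=\|v(\log r)\|^{2}$.

\begin{corollary}\label{threespheres}
Let $w$ be dissipative in $B_{R'}^{+}$, let $R<R'$ and $0<\rho\leq2R/3$, and let $k\geq1$ be an integer. Put
\[
K=k^{4}(9/4)^{k}\big(G_{k}(\rho)+G_{k}(R)\big).
\]
Then
\begin{equation}\label{ts1}
\int_{\log\rho}^{\log(2R/3)}\|v'\|^{2}\,d\tau\leq CK,
\end{equation}
and for $\rho\leq r\leq2R/3$,
\begin{equation}\label{ts2}
G_{k}(r)\leq CK\min\Big\{\log\frac{3r}{2\rho},\ \log\frac{R}{r}\Big\}.
\end{equation}
\end{corollary}

\begin{proof}
Apply Theorem~\ref{key} with $\tau_{-}=\log(2\rho/3)$ and $\tau_{+}=\log R$. Since $H$ is non-decreasing,
\[
E\leq(2\rho/3)^{-2k}H(\rho)+(2R/3)^{-2k}H(R)=(9/4)^{k}\big(G_{k}(\rho)+G_{k}(R)\big).\qedhere
\]
\end{proof}

\begin{lemma}\label{onecentre}
Let $w\not\equiv0$ be dissipative in $B_{4\rho}^{+}(x_{0})$, and let $\Theta=M(x_{0},4\rho)/M(x_{0},\rho)$. Then
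\[
M(x_{0},2r)\leq\Theta^{C}M(x_{0},r)\qquad\text{for }0<r\leq\rho.
\]
\end{lemma}

\begin{proof}
By translation and scaling we may assume that $x_{0}=0$ and $\rho=1/2$. By Lemma~\ref{elementary}(a),(b), we have $16\leq\Theta<\infty$, and \eqref{HM} gives $H(1)\leq C\Theta H(1/2)$. Therefore $G_{k}(1/2)\geq c\,4^{k}\Theta^{-1}G_{k}(1)$.

Now use \eqref{ts2} with $R=1$, middle radius $1/2$ and any inner radius $r\leq1/2$. This gives a constant $C_{1}=C_{1}(n,a)$ such that
\[
(16/9)^{k}\,G_{k}(1)\leq C_{1}k^{4}\Theta\,\big(G_{k}(r)+G_{k}(1)\big).
\]
Let $k$ be the least positive integer with $(16/9)^{k}\geq2C_{1}k^{4}\Theta$. Then $k\leq C\log\Theta$, and
\begin{equation}\label{lower}
G_{k}(1)\leq G_{k}(r)\qquad\text{for all }r\leq1/2.
\end{equation}

For $r\leq1/4$, apply \eqref{ts2} again, with radii $r$, $2r$ and $1$. The minimum in \eqref{ts2} is now at most $\log3$. In view of \eqref{lower}, we obtain $G_{k}(2r)\leq Ck^{4}(9/4)^{k}G_{k}(r)$. For $1/4\leq r\leq1/2$, monotonicity of $H$ and \eqref{lower} give
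\[
H(2r)\leq H(1)\leq16^{k}H(1/4)\leq16^{k}H(r).
\]
In both cases $H(2r)\leq\Theta^{C}H(r)$. Multiplying by $r^{n-1+a}$ and integrating in $r$ completes the proof.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

By Lemma~\ref{difference}, it suffices to prove Theorems A, B and C for a dissipative function $w$.

\begin{proof}[Proof of Theorem C]
This is the first estimate of Theorem~\ref{key}, with $\tau_{-}=\log\rho$ and $\tau_{+}=\log R$, written in the original coordinates.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Lemma~\ref{elementary} we have $1\leq N<\infty$. Lemma~\ref{onecentre} with $x_{0}=0$ and $\rho=1/4$ gives $M(0,1/16)\geq e^{-CN}M(0,1)$.

Let $x,\widetilde x\in B_{1/2}'$ with $|x-\widetilde x|\leq1/16$, and suppose that $M(\widetilde x,1/16)\geq e^{-L}M(0,1)$ for some $L\geq1$. Then
\[
M(x,1/8)\geq e^{-L}M(0,1)\geq e^{-L}M(x,1/2).
\]
Lemma~\ref{onecentre} with $\rho=1/8$ now gives $M(x,2r)\leq e^{CL}M(x,r)$ for all $r\leq1/8$. In particular $M(x,1/16)\geq e^{-CL}M(0,1)$.

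Any $x_{0}\in B_{1/2}'$ can be reached from the origin in eight such steps. This proves the first inequality in \eqref{doubling}, together with the bound $M(x_{0},1/8)\geq e^{-CN}M(0,1)$. The second inequality follows by iterating the first.

For the last assertion, apply \eqref{doubling} in a small ball centred at $x_{0}$. If $w$ vanishes to infinite order at $x_{0}$, it must vanish identically in that half-ball. By Lemma~\ref{elementary}(b), it then vanishes everywhere.
\end{proof}

\begin{proof}[Proof of Theorem B]
We translate $x_{0}$ to the origin. By \eqref{HM}, we may replace $r^{-n-a}M(0,r)$ by $H(r)$, both in the definition of the vanishing orders and in the hypothesis of (ii).

(i) Let $\nu_{-}\leq\nu_{+}$ be the two orders. We have $\nu_{-}\geq0$ because $H$ is non-decreasing, and $\nu_{+}<\infty$ by Theorem~A. If $\nu_{+}\leq1$, take $k=0$.

Otherwise let $k\geq1$ be the largest integer less than $\nu_{+}$. Then $G_{k}(\rho_{i})\to0$ along some sequence $\rho_{i}\to0$. Fix a small $R$ and let $\rho=\rho_{i}\to0$ in \eqref{ts2}. We obtain
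\[
G_{k}(r)\leq Ck^{4}(9/4)^{k}G_{k}(R)\log(R/r)\qquad\text{for }r\leq2R/3.
\]
Hence $k\leq\nu_{-}\leq\nu_{+}\leq k+1$.

(ii) There are sequences $\rho_{i}\to0$ and $R_{i}\to\infty$ along which $G_{k}\to0$. By \eqref{ts1}, $v'=0$ on the whole cylinder. So $G_{k}$ is constant, and the constant must be zero.
\end{proof}

\begin{proof}[Proof of the Corollary]
(i) The rescaled functions are dissipative and have norm $1$ in $L^{2}(B_{1}^{+})$. By \eqref{doubling}, for each $R$ they are bounded in $L^{2}(B_{R}^{+})$ once $i$ is large. Lemma~\ref{elementary}(c) and a diagonal argument give a convergent subsequence, and its limit has norm $1$ in $L^{2}(B_{1}^{+})$.

(ii) Let $u_{\varepsilon}$ be the translate $u(x+\varepsilon e_{i})$, the rotation of $u$ through the angle $\varepsilon$ in the $(x_{i},x_{l})$-plane, or the dilate $e^{-\lambda\varepsilon}u(e^{\varepsilon}x)$, according to the choice of $X$. Fix $\rho<1$. Since $\psi=0$, the function $u_{\varepsilon}$ is a solution in $B_{\rho}^{+}$ for small $\varepsilon$. The quotients $(u_{\varepsilon}-u)/\varepsilon$ are therefore dissipative, and they converge to $Xu$ in $L^{2}(B_{\rho}^{+})$. By Lemma~\ref{elementary}(c), $Xu$ is dissipative in every smaller half-ball. The conclusion follows from Theorem~A, which we have proved for all dissipative functions.
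\end{proof}

\appendix
\section{Two estimates for arguments}

Recall that $0<s\leq1/2$ and $\gamma(\zeta)=\Gamma(\zeta+s)/\Gamma(\zeta)$.

\begin{lemma}\label{gamma1}
If $\operatorname{Re}\zeta>0$ and $\operatorname{Im}\zeta>0$, then $\gamma(\zeta)$ has an argument in the interval $[s\arg\zeta,\ \arg\zeta]\subset(0,\pi/2)$.
\end{lemma}

\begin{proof}
Euler's product formula gives
\[
\gamma(\zeta)=\lim_{L\to\infty}L^{s}\prod_{h=0}^{L}\frac{\zeta+h}{\zeta+h+s}.
\]
Hence $\sum_{h\geq0}\big(\phi(h)-\phi(h+s)\big)$ is an argument of $\gamma(\zeta)$, where $\phi(x)=\arg(\zeta+x)$. On $[0,\infty)$ the function $\phi$ is convex and decreases to zero. Therefore
\[
s\big(\phi(h)-\phi(h+1)\big)\leq\phi(h)-\phi(h+s)\leq\phi(h)-\phi(h+1).
\]
Sum over $h$.
\end{proof}

\begin{lemma}\label{gamma2}
Let $\alpha=(h-it)/2$ with $h\in\mathbb{Z}$ and $t>0$. Then $\sin\pi\alpha/\sin\pi(\alpha+s)$ has argument $\varepsilon-\pi/2$, where
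\[
(1-2s)\arctan(\pi t/2)\leq\varepsilon<\pi/2.
\]
\end{lemma}

\begin{proof}
Let $x=\pi t/2$ and $T=\tanh x\in(0,1)$. Then $\cot\pi\alpha=i/T'$, where $T'=T$ if $h$ is even and $T'=1/T$ if $h$ is odd. Thus
\[
\frac{\sin\pi(\alpha+s)}{\sin\pi\alpha}=\cos\pi s+\frac{i}{T'}\sin\pi s.
\]
Since $\cos\pi s\geq0$, this number has argument $\pi/2-\varepsilon$, where $\varepsilon=\arctan(T'\cot\pi s)\in[0,\pi/2)$. As $T'\geq T$ and $\arctan$ is concave on $[0,\infty)$,
\[
\varepsilon\geq T\arctan(\cot\pi s)=(1-2s)\,\frac{\pi}{2}\,T.
\]
Finally, $\sinh x\geq x$ implies that
\[
T\geq\frac{x}{\sqrt{1+x^{2}}}=\sin(\arctan x)\geq\frac{2}{\pi}\arctan x.\qedhere
\]
\end{proof}

\end{document}
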